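# A de Rham–Bogomolov theorem for Kähler manifolds with split tangent bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the non-uniruled compact Kähler manifolds whose tangent bundle splits holomorphically. Every such splitting is parallel for some Kähler metric. A finite étale cover is an explicit smooth family of tori over the product of a locally symmetric variety and of one compact factor for each summand. This contains the classification, in every codimension, of the foliations with numerically trivial canonical bundle on these manifolds.

## 1) Introduction

### 1.1 The Kähler–Einstein case

By de Rham's theorem, a parallel splitting of the tangent bundle of a compact Riemannian manifold comes from a product decomposition of its universal cover. A holomorphic splitting carries, a priori, no metric information. The two notions meet when there is a Kähler–Einstein metric.

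**Theorem 1.1** ([B2]). *Let $X$ be a compact Kähler–Einstein manifold. Every holomorphic decomposition $T_X=F_1\oplus\dots\oplus F_k$ is induced by a product decomposition of the universal cover $\tilde X$.*

In this situation $X$ itself can be described up to a finite étale cover. This follows from Bogomolov's theorem when $c_1(X)=0$ ([Bo], [B1]), and from the theorems of Nadel and Frankel when $K_X$ is ample ([N], [F]).

Touzet [T] extended Bogomolov's theorem to regular foliations of codimension one with numerically trivial canonical bundle. In the central case he splits the tangent bundle, makes the splitting parallel, and studies $\pi_1(X)$ as a lattice of isometries. We carry out the last two steps for an arbitrary splitting, with no hypothesis on ranks or Chern classes.

### 1.2 The general case: examples and results

Here are three constructions of compact Kähler manifolds with a splitting $T_X=F_1\oplus\dots\oplus F_k$. Any factor may be a point.

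**i)** A product $Y_1\times\dots\times Y_k$ of compact Kähler manifolds.

**ii)** A quotient $S=(\mathbb D_1\times\dots\times\mathbb D_k)/\Gamma_S$, where the $\mathbb D_j$ are bounded symmetric domains and $\Gamma_S\subset\prod\operatorname{Aut}(\mathbb D_j)$ is a torsion-free cocompact lattice.

**iii)** A family of tori over the product of i) and ii), built as follows. Put $B_j=\mathbb D_j\times\tilde Y_j$. Let $V_j$ be a real symplectic vector space, and let $\tau_j$ be a holomorphic map from $B_j$ to the Siegel space of compatible complex structures on $V_j$. Give
$$M_j=V_j\times B_j$$
the complex structure equal to $\tau_j(b)\oplus J_{B_j}$ at $(v,b)$. This is the total space of a holomorphic vector bundle on $B_j$. Let $\Gamma\subset\prod\operatorname{Aut}(M_j)$ be a group such that:

- it acts on each $M_j$ by maps $(v,b)\mapsto(a(v),g(b))$, with $a$ affine and symplectic;
- the kernel of its action on $\prod B_j$ is a lattice $\Lambda$ of translations of $\bigoplus V_j$;
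- $\Gamma/\Lambda$ is the group $\Gamma_S\times\prod\pi_1(Y_j)$ acting on $\prod B_j$.

Then $X=(\prod M_j)/\Gamma$ is a compact Kähler manifold with a smooth fibration in complex tori
$$X\longrightarrow S\times Y_1\times\dots\times Y_k,$$
and the bundles $T_{M_j}$ define a splitting of $T_X$. The manifold $X$ is uniruled exactly when some $Y_j$ is.

Construction iii) includes i) and ii), the linear splittings of tori, and the Kuga families. Our two main results say that, outside the uniruled case, nothing else occurs.

**Theorem 1.2.** *Let $X$ be a compact Kähler manifold which is not uniruled, and let $T_X=F_1\oplus\dots\oplus F_k$ be a holomorphic splitting. Then $X$ has a Kähler metric for which the $F_j$ are parallel and pairwise orthogonal.*

**Theorem 1.3.** *Under the same hypotheses, a finite étale cover of $X$, with its induced splitting, is given by construction* iii).

**Corollary 1.4.** *If moreover $X$ is of general type, or has a nonzero Chern number, then a finite étale cover of $X$, with its splitting, is a product $S\times Y_1\times\dots\times Y_k$.*

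**Corollary 1.5.** *Let $X$ be a non-uniruled compact Kähler manifold and $\mathcal F\subset T_X$ a saturated subsheaf of any rank with $c_1(\mathcal F)=0$. Then a finite étale cover of $X$ is a product $Z\times W$ on which $\mathcal F=T_Z\oplus\mathcal U$, where:*

- *$Z$ is a simply connected Calabi–Yau manifold;*
- *$W$ is a smooth family of tori as in* iii)*;*
- *$\mathcal U$ is the linear foliation of the fibres defined by a space $V_j$ whose complex structure $\tau_j$ is constant.*

**Remark 1.1.** The hypothesis on $X$ cannot be dropped. Theorem 1.2 fails for a flat $\mathbb P^1$-bundle with non-unitary holonomy. We do not treat uniruled manifolds.

Beauville [B2] classified the surfaces with split tangent bundle and conjectured that integrable splittings come from the universal cover. After partial results, among them [B,P,T] and [H], the conjecture for two summands was proved in [OA]. That theorem is one of our starting points. It describes $\tilde X$, whereas Theorems 1.2 and 1.3 describe the action of $\pi_1(X)$, and hence $X$.

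The results closest to Corollary 1.5 are those of [T], [L,P,T], [P,T], [Dr] and [D,P,P,T]. They concern small rank or codimension, foliations with a compact leaf, and foliations with numerically flat tangent bundle. Riemannian and foliated relatives of the Nadel–Frankel theorem are found in [F,W] and [C,T].

### 1.3 Structure of the article

The main difficulty is that $X$ is not known to have a Kähler class adapted to the splitting. In Section 2 we show that the splitting defines a bounded flow on $H^{1,1}(X,\mathbb R)$, and that a Kähler class fixed by this flow satisfies a hard Lefschetz theorem for each summand. In Section 3 we find such a class on a modification of $X$, using the cone theorem.

In Section 4, Yau's theorem and a rescaling argument give Theorem 1.2. Section 5 determines the isometry group of $\tilde X$ and proves Theorem 1.3.

Besides published results, we use theorems from the preprints [O], [C,P], [OA], [H,Pa] and [H,X]. They are stated as Theorems 2.1, 2.2 and 3.1. Abundance is not used.

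## 2) The associated flow in cohomology

### 2.1 Preliminaries

From now on $X$ is a connected, non-uniruled compact Kähler manifold of dimension $n$, and $\Gamma=\pi_1(X)$.

**Theorem 2.1** ([O], [C,P]). *The class $K_X$ is pseudo-effective, and so is $-c_1(\mathcal E)$ for every coherent subsheaf $\mathcal E\subset T_X$.*

Until the end of Section 4 we consider a splitting $T_X=F_1\oplus F_2$ with ranks $r,s\geq1$. Both bundles $\det F_j^*$ are pseudo-effective. By Demailly's theorem [D2], $F_1$ and $F_2$ are therefore integrable.

**Theorem 2.2** ([OA]). *If the tangent bundle of a compact Kähler manifold is the sum of two integrable subbundles, its universal cover is a product inducing this splitting.*

Thus $\tilde X=M_1\times M_2$, and $\Gamma$ acts diagonally. We write $(x,y)$ for local product coordinates. A *transverse volume of type 1* is an $(r,r)$-form on $X$ locally equal to
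$$\mu_1=e^{\varphi(x)}\,i^{r^2}dx\wedge d\bar x,\qquad dx=dx_1\wedge\dots\wedge dx_r,$$
with $\varphi$ quasi-plurisubharmonic. It is closed and bounded. Type 2 is defined in the same way.

**Lemma 2.1.** *A singular metric on $\det F_j^*$ with plurisubharmonic weights defines a transverse volume of type $j$.*

**Proof.** This is the argument of Brunella recalled in [T, Lemma 4.2]. Take $j=1$. The weights define a global form $\mu_1=e^{\varphi(x,y)}i^{r^2}dx\wedge d\bar x$. The current $dd^c\mu_1$ is positive and exact, hence zero. So for almost every $x$, the function $e^{\varphi(x,\cdot)}$ is pluriharmonic. Its logarithm is plurisubharmonic, so it is constant. ∎

### 2.2 Split classes

The projection onto $F_1$ extends to a derivation of $\Omega_X^\bullet$, equal to multiplication by $a$ on $\Lambda^aF_1^*\otimes\Lambda^bF_2^*$. It induces a derivation $\delta$ of the algebra
$$H^*(X,\mathbb C)=\bigoplus H^q(X,\Omega_X^p).$$
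Let $\bar\delta$ be its complex conjugate. Both preserve the Hodge decomposition, are idempotent on $H^{1,1}$, and equal $r$ on $H^{n,n}$. We do not assume that they commute. Put
$$R=i(\delta-\bar\delta),\qquad g_\theta=e^{\theta R}\quad(\theta\in\mathbb R).$$
The $g_\theta$ are real ring automorphisms which preserve intersection numbers.

A class $\xi\in H^{1,1}(X,\mathbb R)$ is *split* if $R\xi=0$. In that case $\xi_1=\delta\xi=\bar\delta\xi$ and $\xi_2=\xi-\xi_1$ are real. Looking at the eigenvalues of $\delta$, one gets $\xi_1^{r+1}=\xi_2^{s+1}=0$.

**Lemma 2.2.**

(a) *The class $K_X$ is split. So is the class of any divisor whose lift to $\tilde X$ is pulled back from $M_1$ or from $M_2$.*

(b) *Every class in $R\,H^{1,1}(X,\mathbb R)$ has degree zero on every compact curve of $\tilde X$.*

**Proof.** (a) Suppose that the transition functions $g_{ab}$ of a line bundle depend only on $x$. Then the cocycle $d\log g_{ab}$ has values in $F_1^*$. The Chern class is fixed by $\delta$ and, being real, by $\bar\delta$. If the $g_{ab}$ depend only on $y$, the class is killed by both operators. This applies to the divisors in the statement and to the $\det F_j^*$.

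(b) The $M_j$ are simply connected. By the Künneth formula, a compact curve $C\subset\tilde X$ is therefore homologous to $C_1\times\{y\}+\{x\}\times C_2$, where $C_j$ is its direct image in $M_j$. Integrating a Dolbeault representative gives $\delta\xi\cdot C=\xi\cdot(C_1\times\{y\})$. For real $\xi$ this number is real, so it equals $\bar\delta\xi\cdot C$. ∎

**Lemma 2.3.** *The flow $g_\theta$ is bounded on $H^{1,1}(X,\mathbb R)$.*

**Proof.** Let $\mathfrak d$ be the Lie algebra of the group of linear automorphisms of $H^{1,1}(X,\mathbb R)$ which multiply the polynomial $\xi^n$ by a constant.

First, $\mathfrak d$ has no nonzero element $U$ with $U^2=0$. Indeed, $(\xi+tU\xi)^n=e^{ct}\xi^n$ is then a polynomial in $t$, so $c=0$. Hence $\xi^{n-1}\cdot U\xi=0$ and $\xi^{n-2}\cdot(U\xi)^2=0$. The Hodge index theorem gives $U\xi=0$ for every Kähler class $\xi$, so $U=0$.

The operators $R$ and $D=\delta+\bar\delta-1$ belong to $\mathfrak d$. Since $\delta$ and $\bar\delta$ are idempotent,
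$$DR=-RD,\qquad D^2=1+R^2 .$$
For a real polynomial $f$ we get
$$[D,f(R^2)R]=2f(R^2)DR,\qquad [D,f(R^2)DR]=2f(R^2)(1+R^2)R .$$
By induction on the degree, $\mathfrak d$ contains all the operators $f(R^2)R$ and $f(R^2)DR$.

Let $m$ be the minimal polynomial of $R^2$ on the image of $R$. Write $m=pq$ with $p$ irreducible over $\mathbb R$, and put $U=q(R^2)R$. Then $U\neq0$ and $p(R^2)U=0$. If $p$ divided $q$ we would have $U^2=0$. So $m$ has simple roots.

Suppose that $p$ has a root outside $(-\infty,-1]$. Then there is a real polynomial $a$, prime to $p$, with $a(t)^2\equiv1+t$ modulo $p$. The two elements $a(R^2)U\pm DU$ of $\mathfrak d$ have square
$$\big(a(R^2)^2-1-R^2\big)U^2=0 .$$
Both therefore vanish. This gives $a(R^2)U=0$, hence $U=0$, a contradiction.

Thus $R$ is annihilated by $t\,m(t^2)$, whose roots are simple and purely imaginary. ∎

### 2.3 A Lefschetz theorem for each summand

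**Proposition 2.1.** *Let $\beta=\beta_1+\beta_2$ be a split Kähler class and let $\mu_1,\mu_2$ be transverse volumes of types 1 and 2. Then $[\mu_1]$ and $[\mu_2]$ are positive multiples of $\beta_1^r$ and $\beta_2^s$.*

The statement is suggested by the theory of $SL_2$-orbits [C,K,S]. We give a direct proof.

**Proof.** Give $H^*(X,\mathbb C)$ the Hodge inner product of $\beta$, and its endomorphisms the Hilbert–Schmidt product. Let $L,L_1,L_2$ be the multiplications by $\beta,\beta_1,\beta_2$. Let $(L,h,L^*)$ be the Lefschetz $\mathfrak{sl}_2$-triple. The isotypic components of its adjoint action on endomorphisms are mutually orthogonal and stable under $U\mapsto U^*$.

The real operator $A=\delta+\bar\delta-r$ preserves bidegrees and is skew for the Poincaré pairing. It satisfies
$$[A,L]=[A,L_1]=2L_1 .$$
In particular $[L,[L,A]]=0$. Hence $A=A_0+h_1$, where $A_0$ commutes with $\mathfrak{sl}_2$ and $h_1=[L_1,L^*]$ lies in the isotypic component of the 3-dimensional representation.

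On each $H^{p,q}$ the Hodge star is a scalar multiple of the Weyl element $w\in SL_2$. Therefore $A^*=-w^{-1}Aw=-A_0+h_1$. So $A_0$ is skew-adjoint and $h_1$ is self-adjoint.

We claim that $[A_0,L_1]=0$. Consider the real vector space of operators $U$ of degree 2 such that $[L,U]=0$ and $[U,L^*]$ is self-adjoint. It contains $L_1$ and is stable under $\operatorname{ad}A_0$. On this space, define the $\operatorname{ad}A_0$-invariant trilinear form
$$t(U_1,U_2,U_3)=\operatorname{Re}\big\langle[[U_1,L^*],U_2],\,U_3\big\rangle .$$
It is symmetric in $U_2,U_3$, because $[U_1,L^*]$ is self-adjoint. It is also symmetric in $U_1,U_2$. Indeed,
$$[[U_1,L^*],U_2]-[[U_2,L^*],U_1]=[[U_1,U_2],L^*]$$
lies in the isotypic component of the 5-dimensional representation, which is orthogonal to $U_3$.

Put $U=[A_0,L_1]=2L_1-[h_1,L_1]$. Symmetry and invariance give $t(L_1,L_1,U)=0$. Skew-adjointness of $A_0$ gives $\operatorname{Re}\langle L_1,U\rangle=0$. Hence
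$$\|U\|^2=2\operatorname{Re}\langle L_1,U\rangle-t(L_1,L_1,U)=0,$$
which proves the claim.

It follows that $[A_0,h_1]=0$, $[h_1,L_1]=2L_1$ and $[h_1,L_2]=0$. In the identity $h_1=[L_1,L_1^*]+[L_1,L_2^*]$, the last term has weight 2 for $\operatorname{ad}h_1$ and the other two have weight 0. So the last term vanishes, and $(L_1,h_1,L_1^*)$ is an $\mathfrak{sl}_2$-triple.

Now $\delta[\mu_1]=\bar\delta[\mu_1]=r[\mu_1]$, so $A[\mu_1]=r[\mu_1]$. The operator $A$ is normal with self-adjoint part $h_1$. Thus $[\mu_1]$ has weight $r$ for $h_1$, and lies in the image of $L_1^r$. As it has degree $2r$, it is a multiple of $\beta_1^r$. Intersecting with $\beta^s$ shows that the multiple is positive. The case of $\mu_2$ is symmetric. ∎

## 3) Construction of a split Kähler class

A *product modification* of $X$ is a compact Kähler manifold $\hat X=(\hat M_1\times\hat M_2)/\Gamma$, where each $\hat M_j\to M_j$ is a $\Gamma$-equivariant proper modification of manifolds. Section 2 applies to $\hat X$. Pull-back by the natural map $p:\hat X\to X$ commutes with $R$.

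**Proposition 3.1.** *Some product modification of $X$ has a split Kähler class.*

### 3.1 The minimal model program

Let $Y$ be a normal compact Kähler space. A class $\xi\in H^{1,1}_{BC}(Y)$ is a *klt adjoint class* if, on some resolution $\nu:Y_1\to Y$,
$$\nu^*\xi=K_{Y_1}+\Delta+\kappa .$$
Here $\kappa$ is nef, and $\Delta$ is a real divisor with simple normal crossings, with coefficients $<1$ and with $\nu_*\Delta\geq0$. In other words, $\xi$ is the class of a generalized klt pair.

**Theorem 3.1** ([H,Pa]; [H,X, Theorems 1.3 and 1.5]).

(a) *A klt adjoint class which is nonnegative on all rational curves is nef.*

(b) *Let $\alpha$ be a Kähler class on $X$ and let $N>0$. The minimal model program for the big class $K_X+\alpha/N$, with scaling of $\alpha$, is a finite sequence $X\dashrightarrow X'$ of extremal divisorial contractions and flips of compact Kähler spaces. It ends with a log terminal model. Thus, on a common resolution $p:\hat X\to X$, $q:\hat X\to X'$,*
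$$p^*(\alpha+NK_X)=P+E,\tag{3.1}$$
*where $P$ is the pull-back of a nef and big class on $X'$, and $E$ is effective and $q$-exceptional.*

Since the scaling class is $\alpha$, all the contracted rays are $K$-negative. So the steps are those of the ordinary program, and the successive models have terminal singularities.

**Lemma 3.1.** *The universal cover of $X'$ is a product $M_1'\times M_2'$ with a diagonal action of $\Gamma$. One can take for $\hat X$ a product modification such that $q$ is induced by proper modifications $\hat M_j\to M_j'$.*

**Proof.** We use two theorems of Takayama [Ta]. The fundamental group of a klt space is unchanged by resolution. It is also unchanged by a contraction for which $-K$ is relatively ample.

Let $\phi:Y\to Z$ be one of the extremal contractions. Assume inductively that $\tilde Y=N_1\times N_2$, with a diagonal action. By Takayama's theorem, $\phi$ lifts to a proper map $\tilde\phi:\tilde Y\to\tilde Z$ with the same fibres.

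Let $C$ be a curve contracted by $\tilde\phi$. As in Lemma 2.2, it is homologous to $C_1\times\{y\}+\{x\}\times C_2$ for *every* $(x,y)$. The ray is extremal, so both terms are contracted. Since the fibres are connected and projective, any two points of a fibre are joined by a chain of curves. Hence $\tilde\phi(x,y)=\tilde\phi(x',y')$ implies
$$\tilde\phi(x,\cdot)=\tilde\phi(x',\cdot)\qquad\text{and}\qquad\tilde\phi(\cdot,y)=\tilde\phi(\cdot,y').$$
Let $\phi_j:N_j\to N_j'$ be the Stein factorization of the restriction of $\tilde\phi$ to a slice. Then $\tilde\phi$ and $\phi_1\times\phi_2$ have the same fibres and normal targets. So $\tilde Z=N_1'\times N_2'$ and $\tilde\phi=\phi_1\times\phi_2$.

Suppose that $\phi$ is small. In sufficiently divisible degrees, the relative canonical algebra of $\tilde\phi$ is
$$\bigoplus_m\ \phi_{1*}\mathcal O(mK_{N_1})\boxtimes\phi_{2*}\mathcal O(mK_{N_2}).$$
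The algebra of each factor is locally finitely generated, as one sees by restricting to an open set where the other map is an isomorphism of manifolds. The flip is therefore covered by the product of the two relative Proj's. This cover is universal by Takayama's theorem, which completes the induction.

Finally, let $\hat M_j$ be the canonical resolution [B,M] of the graph of $M_j\dashrightarrow M_j'$. The group $\Gamma$ acts cocompactly on this graph, so the resolution is a finite sequence of blow-ups with invariant centres. Hence $(\hat M_1\times\hat M_2)/\Gamma$ is an iterated blow-up of the graph of $X\dashrightarrow X'$, and is Kähler. ∎

### 3.2 Proof of Proposition 3.1

Fix a Kähler class $\alpha$ on $X$. For each $N$ choose $\hat X$, $P$ and $E$ as above. They depend on $N$. By Lemma 2.2(a), the class $p^*K_X$ and the exceptional divisors of $p$ and $q$ are split. Therefore
$$g_\theta P=P+p^*(g_\theta\alpha-\alpha)=p^*(g_\theta\alpha+NK_X)-E.\tag{3.2}$$
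Let $\Theta$ be the set of $\theta\in\mathbb R$ such that $g_\theta\alpha+N_0K_X$ is big for some $N_0\geq0$. It contains $0$.

**Step 1.** *If $\theta\in\Theta$, then $g_\theta P$ is nef for all large $N$.*

By Lemma 2.2(b), the class $g_\theta P-P$ vanishes on the compact curves of $\hat M_1\times\hat M_2$. In particular it vanishes on the curves contracted by $q$. Since $X'$ has rational singularities, it is the pull-back of a class $\sigma$ on $X'$ [H,Pe, Lemma 3.3].

A rational curve of $X'$ lifts to $M_1'\times M_2'$. By Hironaka's Chow lemma, this lift is the image of a compact curve of $\hat M_1\times\hat M_2$. So $\sigma$ vanishes on all rational curves. Thus $g_\theta P=q^*\xi'$, where $\xi'$ is nonnegative on rational curves.

The class $\xi=g_\theta\alpha+N_0K_X$ is big. On a suitable modification it is the sum of a nef class and an effective real divisor [D1]. Hence $K_X+t\xi$ is a klt adjoint class for all small $t>0$. Take $t=1/(N-N_0)$. By (3.2),
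$$q^*(t\xi')=p^*(K_X+t\xi)-tE .$$
The divisor $E$ is effective and $q$-exceptional, and $X\dashrightarrow X'$ extracts no divisor. So $t\xi'$ is a klt adjoint class on $X'$. It is nef by Theorem 3.1(a).

**Step 2.** *One has $\Theta=\mathbb R$.*

By Lemma 2.3, there is $C>0$ such that $C\alpha-g_\theta\alpha$ is Kähler for all $\theta$. Put $c=1/(2nC)$. By the same lemma, there is $\varepsilon>0$ such that $g_{\theta'}\alpha-g_\theta\alpha+c\alpha$ is Kähler whenever $|\theta'-\theta|\leq\varepsilon$.

Let $\theta\in\Theta$, and let $N$ be so large that $g_\theta P$ is nef. Since $P$ is nef and $K_X$ is pseudo-effective,
$$(g_\theta P)^{n-1}\cdot p^*\alpha=P^{n-1}\cdot p^*g_{-\theta}\alpha\leq C\,P^{n-1}\cdot p^*(\alpha+NK_X)=C\,P^n=C\,(g_\theta P)^n .$$
Moreover $P^n>0$.

Popovici [Po] proved that if $a$ and $b$ are nef and $a^n>n\,a^{n-1}\cdot b$, then $a-b$ is big. So $g_\theta P-c\,p^*\alpha$ is big. For $|\theta'-\theta|\leq\varepsilon$, formula (3.2) then shows that $g_{\theta'}P$ is big, and hence that $g_{\theta'}\alpha+NK_X$ is big. Since $\varepsilon$ does not depend on $\theta$, we get $\Theta=\mathbb R$.

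**Step 3.** *Averaging.*

Let $\alpha_0$ be the mean of $\alpha$ over the compact closure of the group $\{g_\theta\}$. It is split. It lies in the relative interior of the convex hull of the orbit of $\alpha$, because a linear form which is at least equal to its mean along the orbit is constant there. For a small $\eta>0$ we can thus write
$$(1+\eta)\alpha_0-\eta\alpha=\sum\lambda_i\,g_{\theta_i}\alpha$$
as a finite convex combination.

Choose $N$ such that all the $g_{\theta_i}P$ are nef. Choose a $p$-exceptional real divisor $E'$ such that $p^*\alpha-E'$ is Kähler. Then
$$\sum\lambda_i\,g_{\theta_i}P+\eta\,(p^*\alpha-E')=p^*\big((1+\eta)\alpha_0+NK_X\big)-E-\eta E'.$$
The left side is Kähler and the right side is split. ∎

## 4) The metric induced by the splitting

### 4.1 A Monge–Ampère equation

**Proposition 4.1.** *Let $\omega$ be a Kähler form whose class $\beta$ is split, and let $\mu_1,\mu_2$ be transverse volumes of types 1 and 2. There is a continuous function $u$ on $X$ such that*
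$$\omega+dd^cu=T_1+T_2,$$
*where $T_j$ is a bounded, closed, semipositive $(1,1)$-form whose lift to $\tilde X$ comes from $M_j$.*

*If the weights of the $\mu_j$ are smooth, then $T_j$ is a Kähler form on $M_j$, and its volume form is a constant multiple of $\mu_j$.*

**Proof.** By Proposition 2.1 we may assume that $[\mu_1]=\beta_1^r$ and $[\mu_2]=\beta_2^s$. Put
$$\mu=\mu_1\wedge\mu_2=e^\psi\omega^n,\qquad v=\int_X\mu=\beta_1^r\cdot\beta_2^s .$$
Then $\beta^n=\binom nrv$, and $\psi$ is quasi-plurisubharmonic. Choose smooth functions $\psi_i$ decreasing to $\psi$, with $dd^c\psi_i\geq-C\omega$ [D1]. Yau's theorem [Y] gives Kähler forms $\omega_i=\omega+dd^cu_i$, with $\sup u_i=0$, such that
$$\omega_i^n=\binom nr\,c_i\,e^{\psi_i}\omega^n,\qquad c_i\to1 .$$

Yau's estimates of order 0 and 2 require only an upper bound for $\psi_i$ and a lower bound for its Laplacian ([Y]; see also [Pa]). So $|u_i|\leq C'$ and $\omega_i\leq C'\omega$. After extraction, $u_i$ converges uniformly to a function $u$, and $T=\omega+dd^cu$ is bounded and semipositive.

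Define $f_i$ and $f_i'$ by $\omega_i^r\wedge\mu_2=f_i\mu$ and $\omega_i^s\wedge\mu_1=f_i'\mu$. Our normalization gives
$$\int f_i\,\mu=\beta^r\cdot\beta_2^s=v,\qquad\int f_i'\,\mu=v.\tag{4.1}$$
Let $d_i\in(0,1]$ be the product of the squared sines of the principal angles between $F_1$ and $F_2$ for $\omega_i$. This is the ratio of the determinant of $\omega_i$ to the product of the determinants of its two diagonal blocks. Thus
$$d_if_if_i'=c_ie^{\psi_i-\psi}\geq c_i .$$
By (4.1) and the Cauchy–Schwarz inequality,
$$\sqrt{c_i}\int d_i^{-1/2}\mu\ \leq\ \int\sqrt{f_if_i'}\;\mu\ \leq\ v=\int\mu .$$

So, after extraction, $d_i\to1$ almost everywhere. Since $\omega_i\leq C'\omega$, the off-diagonal blocks of $\omega_i$ tend to $0$ in $L^1$. Hence $T=T_1+T_2$ is block diagonal. The four components $d_xT_1$, $d_yT_1$, $d_xT_2$, $d_yT_2$ of $dT$ have different types, so they all vanish. This proves the first assertion.

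If the weights are smooth, take $\psi_i=\psi$. Then $T=\omega_i$ is Kähler and $f_if_i'=1$. By (4.1), $f_i=f_i'=1$. ∎

### 4.2 Equicontinuity

For $y\in M_2$, let $\omega_y$ be the restriction of $\omega$ to $M_1\times\{y\}$. It is a complete metric on $M_1$, and $\gamma^*\omega_{\gamma y}=\omega_y$ for all $\gamma\in\Gamma$.

**Lemma 4.1.** *If the class of $\omega$ is split, there is a constant $C$ such that $\omega_{y'}\leq C\omega_y$ for all $y,y'\in M_2$.*

**Proof.** Transverse volumes exist by Lemma 2.1. Let $u$ and $T_1$ be given by Proposition 4.1.

Suppose that the lemma fails along a sequence $(x_i,y_i,y_i')$. Using $\Gamma$, we may assume that $(x_i,y_i)$ converges to a point $(x_0,y_0)$. Let $\mathbb B\subset M_1$ be a small closed coordinate ball centred at $x_0$. Near $\mathbb B$ write $T_1=dd^c\varphi$, with $\varphi$ continuous.

Let $h_i:\mathbb B\to X$ send $x$ to the class of $(x,y_i')$. Then $|dh_i(x_i)|\to\infty$. All the potentials are continuous, so we can restrict the identity of Proposition 4.1 to a slice. This gives
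$$h_i^*\omega=dd^c(\varphi-u\circ h_i).\tag{4.2}$$

By the Brody–Zalcman lemma, there are $z_i\in\mathbb B$ and $\rho_i\to0$ such that a subsequence of $\zeta\mapsto h_i(z_i+\rho_i\zeta)$ converges to a nonconstant holomorphic map $h:\mathbb C^r\to X$. We may assume that $z_i$ converges, so that $\varphi(z_i+\rho_i\zeta)$ tends to a constant. In the limit, (4.2) becomes
$$h^*\omega=-dd^c(u\circ h).$$
Thus $-u\circ h$ is a bounded plurisubharmonic function on $\mathbb C^r$, hence constant. So $h^*\omega=0$, a contradiction. ∎

### 4.3 Proof of Theorem 1.2

Suppose first that there are two summands. Let $\hat X$ be given by Proposition 3.1. By Lemma 4.1 and its symmetric version, $\Gamma$ acts on each $\hat M_j$ by uniformly bi-Lipschitz maps for a complete metric. By Ascoli's theorem, the closure $G_j$ of its image in $\operatorname{Aut}(\hat M_j)$ is a locally compact group acting properly.

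The elements of $G_j$ are limits of elements of $\Gamma$, so they permute the fibres of the proper map $\hat M_j\to M_j$. Hence $G_j$ acts properly and holomorphically on $M_j$.

It follows that $\Gamma$ is a cocompact lattice in $G=G_1\times G_2$. Let $\omega$ be any Kähler form on $X$, and let $dg$ be the invariant probability measure on $\Gamma\backslash G$. Then
$$\int_{\Gamma\backslash G}g^*\omega\;dg$$
is a $G$-invariant Kähler form on $M_1\times M_2$. Its restriction to a slice $M_1\times\{y\}$ is invariant under $G_1$. It therefore defines on $X$ a smooth closed $(1,1)$-form which is positive on $F_1$ and has kernel $F_2$.

For $k$ summands, apply this to $F_j$ and $\bigoplus_{i\neq j}F_i$. We get closed forms $\eta_j$, each pulled back from the local leaf spaces of its kernel. The Kähler metric $\sum\eta_j$ is locally a product, with factors tangent to the $F_j$. ∎

## 5) Proof of Theorem 1.3

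We may pass to finite étale covers. We may also refine the splitting, since factors can be regrouped in construction iii).

### 5.1 The Ricci-flat factors

Call a holomorphic bundle on a polarized compact Kähler manifold *negative* if all its nonzero coherent subsheaves have negative degree. This property is preserved by finite étale covers, direct sums and tensor products [B,S]. A negative bundle receives no nonzero morphism from a unitary flat bundle. For subbundles of $T_X$, Theorem 2.1 shows that negativity does not depend on the polarization.

By Theorem 2.1 again, $T_X$ has a largest subsheaf $\mathcal Z$ of degree zero. It is saturated, it has $c_1(\mathcal Z)=0$, and every endomorphism of $T_X$ preserves it. We use the following result.

**Theorem 5.1** ([L,P,T, §5]). *On a compact Kähler manifold with pseudo-effective canonical bundle, a saturated subsheaf of the tangent bundle with $c_1=0$ is a subbundle with a holomorphic complement.*

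So $\mathcal Z=\bigoplus(\mathcal Z\cap F_j)$, and each $\mathcal Z\cap F_j$ has a negative complement in $F_j$. After refinement, each $F_j$ is either negative or has $c_1(F_j)=0$. Choose a metric as in Theorem 1.2. By de Rham's theorem, $\tilde X=\prod M_j$ isometrically.

Suppose that $c_1(F_j)=0$. By Lemma 2.1, a flat metric on $\det F_j^*$ defines a smooth transverse volume. Apply Proposition 4.1 to it and to the volume form of the other factors. We obtain a $\Gamma$-invariant Ricci-flat Kähler metric on $M_j$, which we use from now on.

The isometry group of $M_j$ acts cocompactly. As in [T, Proposition 3.2], the Cheeger–Gromoll theorem [C,G] gives $M_j=\mathbb C^l\times Z_j$, where $Z_j$ is a compact simply connected Calabi–Yau manifold. The isometry group of $Z_j$ is finite [B1]. So $Z_j$ is a direct factor of a finite étale cover of $X$, and we remove it.

*We may thus assume that, for each $j$, either $M_j$ is a Euclidean space or $F_j$ is negative.* Let $\omega$ be the product metric, and let $F^-$ be the sum of the negative summands.

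### 5.2 The family of tori

Let $I_j$ be the group of holomorphic isometries of $M_j$, and let $\mathfrak g_j$ be its Lie algebra. Put $I=\prod I_j$ and $\mathfrak g=\bigoplus\mathfrak g_j$. Let $\mathfrak g^-$ be the sum of the $\mathfrak g_j$ for which $F_j$ is negative. The group $\Gamma$ is a cocompact lattice in $I$, so $\Gamma\cap I^0$ is a cocompact lattice in the identity component $I^0$.

A $\Gamma$-invariant subspace of $\mathfrak g^-$ defines, after complexification, a flat bundle on $X$. Evaluation $v\mapsto v^{1,0}$ maps this bundle holomorphically to $F^-$. Playing such maps against stability is an idea that goes back to Nadel [N].

**Lemma 5.1.** *The nilradical $V_j$ of $\mathfrak g_j$ is abelian. The form $\omega$ induces a constant symplectic form on it, and its orbits are complex submanifolds.*

**Proof.** For a Euclidean factor, $V_j$ consists of the translations. Let $\mathfrak n$ be the nilradical of $\mathfrak g^-$ and $\mathfrak a$ its centre. The fields of $\mathfrak a$ commute and preserve $\omega$, so $\omega(v,w)$ is constant for $v,w\in\mathfrak a$. Let $\mathfrak a_0$ be the kernel of this skew form.

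A connected abelian Lie group acting properly and faithfully has trivial principal isotropy. So at a general point, $\mathfrak a_0$ embeds in the tangent space as an isotropic subspace, which is therefore totally real. The flat bundle defined by $\mathfrak a_0$ is then a subsheaf of $F^-$ of degree zero. Hence $\mathfrak a_0=0$.

So $\mathfrak a$ is symplectic, say of dimension $2m$, and it embeds in every tangent space. The inverse of its symplectic form is a $\Gamma$-invariant element of $\Lambda^2\mathfrak a$. It defines a holomorphic section of $\Lambda^2F^-$, which must vanish.

This says that, at every point, the annihilator of $\ker(\mathfrak a_{\mathbb C}\to T^{1,0})$ is isotropic in $\mathfrak a_{\mathbb C}^*$. So the map $\mathfrak a_{\mathbb C}\to T^{1,0}$ has rank at most $m$. The tangent spaces to the orbits have real dimension $2m$, so they are complex.

Finally, let $v,v'\in\mathfrak n$ and $w\in\mathfrak a$. The identity $d\omega(v,v',w)=0$ reads $\omega([v,v'],w)=0$. Hence $[\mathfrak n,\mathfrak n]\cap\mathfrak a=0$. A nonzero ideal of a nilpotent Lie algebra meets its centre, so $\mathfrak n=\mathfrak a$. ∎

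The orthogonal projection onto the tangent spaces of the orbits is a $V_j$-valued 1-form on $M_j$. It is closed, since its components are the forms $\iota_v\omega$ with $v\in V_j$. Write it as $dm_j$, and put $B_j=m_j^{-1}(0)$. Since $m_j(\exp(v)x)=m_j(x)+v$, we obtain a diffeomorphism
$$M_j\simeq V_j\times B_j .$$

The levels of $m_j$ are orthogonal to the orbits, so they are complex submanifolds. The complex structure is therefore $\tau_j(b)\oplus J_{B_j}$, where $\tau_j(b)$ is a compatible complex structure on $V_j$. Its $(0,1)$-space is the kernel of $V_j\otimes\mathbb C\to T_b^{1,0}M_j$, so $\tau_j$ is holomorphic.

The form $\omega$ is the sum of the symplectic forms of the $V_j$ and of a Kähler form $\omega_B$ on $\tilde B=\prod B_j$. The group $I_j$ preserves the two foliations of $M_j$. It acts on $V_j$ by affine symplectic maps and on $B_j$ by holomorphic isometries. Put $V=\bigoplus V_j$, and identify it with a closed normal subgroup of $I$.

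**Lemma 5.2.** *The group $\Lambda=\Gamma\cap V$ is a lattice in $V$. After a finite étale cover, $\pi=\Gamma/\Lambda$ acts freely on $\tilde B$.*

**Proof.** The sum of the compact simple ideals of $\mathfrak g$ lies in $\mathfrak g^-$. With its Killing form, it defines a unitary flat bundle mapping to $F^-$. So it is zero. Now a lattice in a connected Lie group whose Lie algebra has no compact simple ideal meets the nilradical in a lattice. This is a theorem of Mostow; see [G]. It gives the first assertion.

Hence $\pi$ is discrete in $I/V$ and acts properly on $\tilde B$. Passing to a subgroup of finite index, we may assume that $\Gamma$ acts trivially on $\Lambda/3\Lambda$. Its image in $GL(\Lambda)$ is then torsion-free.

Let $c:\Gamma\to V=\Lambda\otimes\mathbb R$ be the translation part of the affine action. Compose it with a $\mathbb Q$-linear retraction $\mathbb R\to\mathbb Q$. This gives a cocycle $c'$ with values in $\Lambda\otimes\mathbb Q$. Its denominators are bounded, because $\Gamma$ is finitely generated. We replace $\Gamma$ by the finite-index subgroup $c'^{-1}(\Lambda)$, which contains $\Lambda$.

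Let $\gamma$ fix a point of $\tilde B$. Some power of $\gamma$ lies in $\Lambda$. So its linear part is trivial and $c(\gamma)\in\Lambda\otimes\mathbb Q$. Then $c(\gamma)=c'(\gamma)\in\Lambda$. The element $c(\gamma)^{-1}\gamma$ of $\Gamma$ fixes a point of $\tilde X$, so $\gamma\in\Lambda$. ∎

We now have a smooth fibration in tori $f:X\to B=\tilde B/\pi$. If $B$ is a point, the proof is finished. We assume that it is not.

**Lemma 5.3.** *The bundle $T_B$ is negative for $\omega_B$.*

**Proof.** In view of the expression of $\omega$, the degree of a pull-back $f^*\mathcal E$ is a fixed positive multiple of the degree of $\mathcal E$. Let $\mathcal V$ be the holomorphic bundle on $B$ defined by the pairs $(V_j,\tau_j)$ for which $F_j$ is negative. Since $f^*\mathcal V\subset F^-$, the bundle $\mathcal V$ is negative. The derivative of $(\tau_j)_j$ is a morphism $T_B\to\mathcal V\otimes\mathcal V$.

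If $T_B$ is not negative, it has a nonzero semistable subsheaf $\mathcal E$ of degree $\geq0$. The morphism above vanishes on $\mathcal E$. So the flow of a local section $\xi$ of $\mathcal E$ preserves the $\tau_j$, and the field $(0,\xi)$ on $V\times\tilde B$ is holomorphic. This embeds $f^*\mathcal E$ in $F^-$, a contradiction. ∎

### 5.3 The locally symmetric factor

The group $I_j/V_j$ acts properly on $B_j$. Its image $\bar I_j$ in the isometry group of $B_j$ is therefore closed. Let $H_j$ be the identity component of $\bar I_j$. Put $H=\prod H_j$, and let $\mathfrak h$ be the Lie algebra of $H$.

**Lemma 5.4.** *The algebra $\mathfrak h$ is semisimple without compact factors. There are biholomorphisms $B_j\simeq\mathbb D_j\times\tilde Y_j$, where $\mathbb D_j$ is a bounded symmetric domain and $\tilde Y_j$ is simply connected. The group $\bar I_j$ acts diagonally, and $H_j=\operatorname{Aut}^0(\mathbb D_j)$ acts trivially on $\tilde Y_j$.*

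**Proof.** Let $\mathfrak r$ be the radical of $\mathfrak g$. The nilradical $V$ is the common kernel of the finitely many weights of $\mathfrak r$ on $\mathfrak g_{\mathbb C}$. The group $\Gamma$ permutes these weights, so it acts on $\mathfrak r/V$ through a finite group. The radical of $\mathfrak h$ is the image of $\mathfrak r/V$. It therefore defines a unitary flat bundle mapping to $T_B$, and it is zero by Lemma 5.3. The sum of the compact simple ideals of $\mathfrak h$ vanishes for the same reason.

Fix $b\in\tilde B$. Let $\mathfrak p$ be the kernel of $\mathfrak h_{\mathbb C}\to T_b^{1,0}\tilde B$. It is a subalgebra. Let $\mathfrak u$ be its orthogonal for the Killing form.

A finite-index subgroup of $\pi$ acts on $\mathfrak h$ by inner automorphisms. So, for $m\geq1$, each invariant element of $\operatorname{Sym}^m\mathfrak h_{\mathbb C}$ defines a holomorphic section of $\operatorname{Sym}^mT_B$ on a finite cover. This section is zero by Lemma 5.3. In other words, all homogeneous invariant polynomials of positive degree vanish on $\mathfrak u$.

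Hence $\mathfrak u$ consists of nilpotent elements and is isotropic for the Killing form. It is thus contained in $\mathfrak p$, and is an ideal of $\mathfrak p$. A subalgebra of nilpotent elements lies in the nilradical of a Borel subalgebra. So $\mathfrak p=\mathfrak u^\perp$ contains a Borel subalgebra: it is parabolic.

Let $\mathfrak k_b\subset\mathfrak h$ be the Lie algebra of the stabilizer of $b$, which is a compact group. Its complexification is $\mathfrak p\cap\bar{\mathfrak p}$. It contains no nonzero nilpotent element of $\mathfrak h$, so $\mathfrak u\cap\bar{\mathfrak u}=0$. Equivalently, $\mathfrak p+\bar{\mathfrak p}=\mathfrak h_{\mathbb C}$. This gives
$$\dim_{\mathbb R}\mathfrak h/\mathfrak k_b=2\dim_{\mathbb C}\mathfrak h_{\mathbb C}/\mathfrak p ,$$
so the orbit $Hb$ is a complex submanifold.

Two parabolic subalgebras share a Cartan subalgebra. So $\mathfrak k_b$ contains a Cartan subalgebra $\mathfrak t$ of $\mathfrak h$. Suppose that $\mathfrak k_b$ is strictly contained in a maximal compactly embedded subalgebra $\mathfrak k$. Choose a root $a$ of $(\mathfrak k,\mathfrak t)$ which is not a root of $\mathfrak k_b$. Then $\mathfrak p$ contains exactly one of the root spaces of $a$ and $-a$. The orbit of $b$ under the corresponding $SU(2)$ is a rational curve.

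The set of points $b$ where $\mathfrak k_b$ is not maximal is open. If it were nonempty, rational curves would cover an open subset of $\tilde X=V\times\tilde B$, and $X$ would be uniruled. So $\mathfrak k_b$ is maximal for every $b$.

A subgroup with such a Lie algebra is connected, contains the centre, and is its own normalizer [He, Chapter VI]. Thus all the stabilizers of $H_j$ in $B_j$ are conjugate to one maximal compact subgroup $K_j$. Each orbit meets the fixed locus $\tilde Y_j$ of $K_j$ in exactly one point. By the slice theorem, the map
$$H_j/K_j\times\tilde Y_j\longrightarrow B_j,\qquad(gK_j,y)\longmapsto gy$$
is a diffeomorphism.

The translates of $\tilde Y_j$ and the orbits are complex submanifolds. The space $H_j/K_j$ has only finitely many invariant complex structures, so the one induced by the orbit of $y$ does not depend on $y$. With this structure, $\mathbb D_j=H_j/K_j$ is a bounded symmetric domain and the map is biholomorphic. Finally, $\bar I_j$ normalizes $H_j$. It therefore permutes the orbits, and it permutes the fixed loci of the maximal compact subgroups. ∎

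We can now conclude. Put $\mathbb D=\prod\mathbb D_j$. The group $\pi\cap H$ is a cocompact lattice in $H$. It is normalized by the image $\pi_{\mathbb D}$ of $\pi$ in $\operatorname{Aut}(\mathbb D)$. By Borel's density theorem, $\pi_{\mathbb D}$ is discrete.

The discrete group $\bar I_j/H_j$ acts properly on $\tilde Y_j=B_j/H_j$. So the image $\pi^{(j)}$ of $\pi$ in $\operatorname{Aut}(\tilde Y_j)$ acts properly discontinuously.

The product $\pi_{\mathbb D}\times\prod\pi^{(j)}$ thus acts properly discontinuously on $\tilde B$. Its subgroup $\pi$ acts cocompactly, so it has finite index. Hence
$$(\pi\cap\pi_{\mathbb D})\times\prod_j(\pi\cap\pi^{(j)})$$
has finite index in $\pi$, and each of its factors acts freely. The corresponding cover of $B$ is a product $S\times Y_1\times\dots\times Y_k$. By Section 5.2, the corresponding cover of $X$ is given by construction iii). ∎

### 5.4 Proof of the corollaries

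Suppose that $V\neq0$ in construction iii). Then $X$ is covered by tori, so it is not of general type. Its Chern classes are pulled back from the base, which has smaller dimension, so its Chern numbers vanish. This proves Corollary 1.4.

For Corollary 1.5, Theorem 5.1 gives a splitting $T_X=\mathcal F\oplus F_2$. By Section 5.1, the factor of $\tilde X$ tangent to $\mathcal F$ is $\mathbb C^l\times Z$, and $Z$ is a direct factor of a finite étale cover. In Section 5.2, the Euclidean factor $\mathbb C^l$ becomes a space $V_j$ whose base $B_j$ is a point. So $\tau_j$ is constant. ∎

## Bibliography

[B1] A. Beauville, *Variétés kähleriennes dont la première classe de Chern est nulle*, J. Differential Geom. 18 (1983).

[B2] A. Beauville, *Complex manifolds with split tangent bundle*, in Complex analysis and algebraic geometry, de Gruyter (2000).

[B,M] E. Bierstone, P. Milman, *Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant*, Invent. Math. 128 (1997).

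[B,P,T] M. Brunella, J. V. Pereira, F. Touzet, *Kähler manifolds with split tangent bundle*, Bull. Soc. Math. France 134 (2006).

[B,S] S. Bando, Y.-T. Siu, *Stable sheaves and Einstein–Hermitian metrics*, in Geometry and analysis on complex manifolds, World Scientific (1994).

[Bo] F. Bogomolov, *Kähler manifolds with trivial canonical class*, Math. USSR Izv. 8 (1974).

[C,G] J. Cheeger, D. Gromoll, *The splitting theorem for manifolds of nonnegative Ricci curvature*, J. Differential Geom. 6 (1971/72).

[C,K,S] E. Cattani, A. Kaplan, W. Schmid, *Degeneration of Hodge structures*, Ann. of Math. 123 (1986).

[C,P] J. Cao, M. Păun, *Remarks on relative canonical bundles and algebraicity criteria for foliations in Kähler context*, arXiv:2502.02183.

[C,T] B. Claudon, F. Touzet, *Structure of Kähler foliations with negative transverse Ricci curvature*, arXiv:2301.06473.

[D1] J.-P. Demailly, *Regularization of closed positive currents and intersection theory*, J. Algebraic Geom. 1 (1992).

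[D2] J.-P. Demailly, *On the Frobenius integrability of certain holomorphic p-forms*, in Complex geometry (Göttingen, 2000), Springer (2002).

[D,P,P,T] S. Druel, J. V. Pereira, B. Pym, F. Touzet, *Numerically flat foliations and holomorphic Poisson geometry*, arXiv:2411.08806.

[Dr] S. Druel, *Some remarks on regular foliations with numerically trivial canonical class*, Épijournal Géom. Algébrique 1 (2017).

[F] S. Frankel, *Locally symmetric and rigid factors for complex manifolds via harmonic maps*, Ann. of Math. 141 (1995).

[F,W] B. Farb, S. Weinberger, *Isometries, rigidity and universal covers*, Ann. of Math. 168 (2008).

[G] A. Geng, *When are radicals of Lie groups lattice-hereditary?*, arXiv:1501.04216.

[H] A. Höring, *Uniruled varieties with split tangent bundle*, Math. Z. 256 (2007).

[H,Pa] C. Hacon, M. Păun, *On the canonical bundle formula and adjunction for generalized Kähler pairs*, arXiv:2404.12007.

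[H,Pe] A. Höring, T. Peternell, *Minimal models for Kähler threefolds*, Invent. Math. 203 (2016).

[H,X] C. Hacon, L. Xie, *On the Kähler MMP and the transcendental base-point-free theorem*, arXiv:2607.24986.

[He] S. Helgason, *Differential geometry, Lie groups, and symmetric spaces*, Academic Press (1978).

[L,P,T] F. Loray, J. V. Pereira, F. Touzet, *Singular foliations with trivial canonical class*, Invent. Math. 213 (2018).

[N] A. Nadel, *Semisimplicity of the group of biholomorphisms of the universal covering of a compact complex manifold with ample canonical bundle*, Ann. of Math. 132 (1990).

[O] W. Ou, *A characterization of uniruled compact Kähler manifolds*, preprint (2025).

[OA] OpenAI, *Universal-cover splitting for compact Kähler manifolds*, preprint (September 2026), github.com/openai/math.

[P,T] J. V. Pereira, F. Touzet, *Foliations with vanishing Chern classes*, arXiv:1210.5916.

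[Pa] M. Păun, *Regularity properties of the degenerate Monge–Ampère equations on compact Kähler manifolds*, Chin. Ann. Math. Ser. B 29 (2008).

[Po] D. Popovici, *Sufficient bigness criterion for differences of two nef classes*, Math. Ann. 364 (2016).

[T] F. Touzet, *Une version feuilletée d'un théorème de Bogomolov*, arXiv preprint (January 2007).

[Ta] S. Takayama, *Local simple connectedness of resolutions of log-terminal singularities*, Internat. J. Math. 14 (2003).

[Y] S.-T. Yau, *On the Ricci curvature of a compact Kähler manifold and the complex Monge–Ampère equation, I*, Comm. Pure Appl. Math. 31 (1978).
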